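\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ii}{{\mathrm{i}}}

\title{Meridian lengths of knots and packings of punctured spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the supremum of the meridian lengths of hyperbolic knots
in the 3--sphere is a constant $P$ defined by horoball packings of
hyperbolic punctured spheres, and that $3+2\sqrt2<P<5.995$.  In
particular, there are knots with meridian longer than $5.82$, so the
conjectured upper bound of $4$ is false, while the known upper bound
of $6$ is not sharp.  Meridian lengths are dense in $[2,P]$, and $P$
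is also the optimal bound on the lengths of reducible and of finite
slopes.  The lower bound on $P$ disproves a conjecture of Hoffman and
Purcell.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The meridian of a hyperbolic knot has a well defined length, measured
on the boundary of the maximal cusp.  Purcell \cite{purcell} proved
that the corresponding slope on a hyperbolic generalized augmented
link is shorter than $4$, and offered this as evidence that $4$ is an
upper bound for all hyperbolic knots in $S^3$.  Her proof relies on a
reflection of the link complement.

In this paper, we identify the optimal bound when no such structure is
assumed.  Let $P$ be the supremum of the numbers $\ell$ for which some
hyperbolic punctured sphere has disjoint embedded horoball
neighborhoods of all its cusps, each with boundary length at least
$\ell$.

\begin{theorem}
\label{thm:main}
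The supremum of the meridian lengths of hyperbolic knots in $S^3$ is
equal to $P$.  Moreover,
\[ 5.828\ldots = 3+2\sqrt2 \;<\; P \;<\; 5.995. \]
\end{theorem}

\subsection{Meridians}

The 6--Theorem of Agol \cite{agol} and Lackenby \cite{lackenby} bounds
the meridian length of a knot in $S^3$ by $6$.  For a knot with $c$
crossings, Adams, Colestock, Fowler, Gillam and Katerman \cite{acfgk}
improved this to $6-7/c$, and to $3-6/c$ if the knot is alternating.
Burton and Kalfagianni \cite{bk} found large families of knots with
meridian length at most $4$.  In the other direction, Agol \cite{agol}
and Purcell \cite{purcell} constructed knots whose meridian lengths
approach $4$ from below.  The conjecture that $4$ is never exceeded is
recorded in \cite{bk} and \cite{hp}, and appears as a question in the
survey \cite{fkp}.  That survey also asks how long the shortest
meridian of a link can be.  The best example given there is a link of
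Goerner \cite{goerner}, with $64$ components, whose meridians have
length $\sqrt{21}\approx 4.58$.

We treat knots and links together, and in other 3--manifolds as well.

\begin{theorem}
\label{thm:general}
Let $Y$ be a closed, connected, orientable 3--manifold.
\begin{enumerate}
\item[(a)] Suppose $Y$ is reducible or has finite fundamental group.
Then for any hyperbolic link in $Y$, and any choice of disjoint
horocusps, some meridian has length at most $P$.
\item[(b)] For any $Y$, every number in $[2,P]$ is a limit of meridian
lengths of hyperbolic knots in $Y$.
\end{enumerate}
\end{theorem}

Part (a) uses the singular punctured spheres of Agol and Lackenby.
The main construction is the one for part (b).  We start with a
totally geodesic punctured sphere, join all but one of its cusps into
a single torus cusp, and close up the manifold using a circle packing
supplied by a theorem of Brooks \cite{brooks}.  Brooks' theorem was
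used to prescribe geometry in knot complements by Purcell and Souto
\cite{ps} and by Fuchs, Purcell and Stewart \cite{fps}, and was
applied to punctured spheres by Hoffman and Purcell \cite{hp}.  Gluing
tangles along 3--punctured spheres, as we do, also appears in work of
Kent and Purcell \cite{kp}.

The difficulty is that a circle packing creates many further cusps,
whose meridians may be short.  We cannot let them become part of the
knot, and filling them along long slopes would usually change the
ambient manifold.  The new step is to string the surplus cusps into
one curve which crosses the original sphere exactly once, at its
unused puncture.  As in the classical light bulb trick, the result of
integral surgery on such a curve does not depend on the framing, so
the slope may be taken as long as we like.

\subsection{Packings}

The problem of finding $P$ is due to Hoffman and Purcell \cite{hp}.
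They showed that it is equivalent to finding the longest reducible
slopes when many cusps may be filled at once.  They proved that
$P\geq 10/\sqrt3=5.773\ldots$, using subdivisions of the icosahedron,
and conjectured that this is the true value.  We use the same
triangulations with a different pattern of edge lengths to show that
it is not.

B\"or\"oczky's density bound, which underlies the 6--Theorem, gives
$P\leq 6$.  That bound concerns the average cusp length, which can be
arbitrarily close to $6$.  We show that the minimum cannot.  Thus
although the 6--Theorem is sharp for toroidal fillings \cite{agol},
Theorem \ref{thm:general} shows that the sharp constant for reducible
fillings and for finite fillings is $P<6$, with one cusp or with many.
We do not determine the numerical value of $P$.

\subsection{Organization}

Section \ref{sec:packings} collects definitions and facts about
packings.  We prove Theorem \ref{thm:general}(a) in Section
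\ref{sec:meridians} and Theorem \ref{thm:general}(b) in Section
\ref{sec:families}.  Section \ref{sec:constant} gives the two bounds
on $P$, completing the proof of Theorem \ref{thm:main}.

\section{Packings of punctured spheres}
\label{sec:packings}

\subsection{The packing constant}

Our hyperbolic surfaces are complete and of finite area.  Horocusps
are open, and the \emph{length} of a horocusp in a surface is the
length of its boundary.

\begin{define}
A \emph{packing} of a hyperbolic punctured sphere $F$ is a choice of
disjoint embedded horocusps, one at each puncture.  So $P$ is the
supremum, over all packings, of the length of the shortest horocusp.

Given a puncture $p_0$ of $F$, let $m(F,p_0)$ be the largest $\ell$
such that the horocusps of length $\ell$ at the punctures other than
$p_0$ are embedded and disjoint.
\end{define}

\begin{lemma}
\label{lemma:free}
We have $P=\sup m(F,p_0)$, and $m(F,p_0)$ takes every value in
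$(2,P)$.
\end{lemma}

\begin{proof}
Shrinking horocusps shows that $P\leq\sup m$.  Conversely, take
horocusps of length $m(F,p_0)$ away from $p_0$, and add a small
horocusp at $p_0$ to obtain a packing.  The $k$--fold cyclic cover
branched over $p_0$ and one other puncture is again a punctured
sphere.  The packing lifts, no length decreases, and the length at
$p_0$ is multiplied by $k$.  Taking $k$ large gives $m(F,p_0)\leq P$.

Next, $m(F,p_0)=e^{d/2}$, where $d$ is the length of the shortest
essential arc with ends on the horocusps of length $1$ away from
$p_0$.  Hence $m$ is continuous on each Teichm\"uller space.  For the
3--punctured sphere, $m=2$.  So if $2<\ell<P$, there is a surface with
at least four punctures and $m>\ell$.  Pinch a curve enclosing two
punctures other than $p_0$.  The pair of pants it cuts off converges
to the 3--punctured sphere, so eventually $m<\ell$.  Now apply the
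intermediate value theorem.
\end{proof}

\subsection{Lambda lengths}

We recall Penner's coordinates \cite{penner}.  Given a horocycle at
each puncture, the \emph{lambda length} of a geodesic arc between
punctures is $e^{d/2}$, where $d$ is the signed distance along the arc
between the horocycles.  Any positive numbers on the edges of an ideal
triangulation are the lambda lengths of a hyperbolic structure with a
choice of horocycles.  In a triangle with lambda lengths $a,b,c$, the
horocyclic arc at the corner opposite $a$ has length $a/(bc)$.

In a packing, all lambda lengths are at least $1$.  We use the
following partial converse; compare \cite[Section 3]{hp}.

\begin{lemma}
\label{lemma:embedded}
If all edges of an ideal triangulation have lambda length in $[1,2]$,
then the horocycles bound a packing.
\end{lemma}

\begin{proof}
In each triangle, every horocyclic arc has length at most $2$, so it
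does not cross the opposite side.  The three sectors cut off are
disjoint because the lambda lengths are at least $1$.  The sectors
therefore glue up to disjoint embedded horocusps.
\end{proof}

We also need the Delaunay triangulation of Epstein and Penner
\cite{ep}, in the following form.  See \cite[Section 5]{penner} or
\cite[Section 4]{glsw}.

\begin{theorem}
\label{thm:delaunay}
A cusped hyperbolic surface with a horocycle at each puncture has an
ideal triangulation with the following properties.  The lambda lengths
of each triangle are the side lengths of a nondegenerate Euclidean
triangle, and the Euclidean angles $\theta,\theta'$ opposite any edge
satisfy $\cos\theta+\cos\theta'\geq0$.
\end{theorem}

\section{Meridians}
\label{sec:meridians}

Let $L$ be a hyperbolic link in $Y$, and fix disjoint horocusps in
$M=Y-L$.  Consider proper maps $\phi\colon F\to M$ of punctured
spheres which take a loop about each puncture to a nontrivial element
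of a cusp group.  Call $\phi$ \emph{essential} if $F$ has at least
three punctures and no essential simple arc between punctures has
image properly homotopic into a cusp.  Call an element of a cusp group
\emph{meridional} if it is a power of the meridian.  The next two
lemmas follow \cite[Sections 3--5]{agol}; we include proofs because
we allow several cusps and need the lengths one at a time.

\begin{lemma}
\label{lemma:essential}
If $Y$ is reducible or $\pi_1(Y)$ is finite, there is an essential map
for which all punctures but at most one are meridional.
\end{lemma}

\begin{proof}
If $Y$ is reducible, take a reducing sphere meeting $L$ minimally.  It
meets $M$ in an incompressible surface with meridional punctures, of
which there are at least three since $M$ is hyperbolic.  Such a
surface is also boundary incompressible, and it is essential by the
loop theorem.

If $\pi_1(Y)$ is finite, a nonzero power of a longitude of $L$ bounds
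a singular disk in $Y$.  So there is a map $\phi$ with exactly one
non-meridional puncture, $p_0$.  Choose one with the fewest punctures.
There are at least three, since $M$ is hyperbolic.  Suppose an
essential simple arc is homotopic into a cusp.  In what follows, a
curve homotopic into a cusp is turned into a puncture, or capped off
by a disk if it is null-homotopic.

If the arc joins distinct punctures, the curve surrounding it is
homotopic into the cusp, and represents the sum of their classes.
Merging the two punctures contradicts minimality.

If the arc joins a puncture $p$ to itself, the curves on its two sides
are homotopic into the cusp, and their classes sum to that of $p$.
They bound disjoint disks, each containing a puncture and neither
containing $p$.  If one of these disks has non-meridional boundary and
misses $p_0$, that disk contradicts minimality.  Otherwise $p\neq p_0$
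and both curves are meridional, so the disk containing $p_0$
contradicts minimality.
\end{proof}

\begin{lemma}
\label{lemma:pleat}
If $\phi\colon F\to M$ is essential, then $F$ has a hyperbolic
structure and a packing in which each horocusp is at least as long as
the corresponding Euclidean geodesic on the boundary of the horocusps
of $M$.
\end{lemma}

\begin{proof}
Since $\phi$ is essential, we may straighten it on the edges and then
the faces of an ideal triangulation.  This gives $F$ a hyperbolic
metric for which $\phi$ is 1--Lipschitz.  The metric is complete,
because the holonomy about each puncture is parabolic and so preserves
horospheres.

Retract the horocusps of $M$ by a large distance $s$.  Near the
punctures they pull back to a packing of $F$, with lengths at least
$e^{-s}$ times those required.  Expand this packing at unit speed.
Suppose a first tangency occurs before time $s$.  The geodesic through
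the point of tangency, perpendicular to the horocycles, is an
essential simple arc.  As $\phi$ is 1--Lipschitz, its image lies in an
original horocusp of $M$, a contradiction.  So we may expand by
distance $s$, which multiplies lengths by $e^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
Let $\ell$ be the length of the shortest meridian.  The two lemmas
give $F$ and $p_0$ with $m(F,p_0)\geq\ell$.  So $\ell\leq P$ by Lemma
\ref{lemma:free}.
\end{proof}

\section{Families with meridians approaching $P$}
\label{sec:families}

By Lemma \ref{lemma:free}, Theorem \ref{thm:general}(b) is a
consequence of the following.

\begin{theorem}
\label{thm:realize}
Let $F$ be a hyperbolic sphere with punctures $p_0,\dots,p_n$, and let
$\ell=m(F,p_0)$.  Every closed, connected, orientable 3--manifold $Y$
contains hyperbolic knots with meridian length arbitrarily close to
$\ell$.
\end{theorem}

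We use upper half space coordinates $(z,t)$, with $z=x+\ii y$.
Suppose a Kleinian group $\Gamma$ has a rank two cusp at $\infty$ with
meridian $z\mapsto z+\ell$.  If $\gamma\in\Gamma$ does not fix
$\infty$, the radius $r(\gamma)$ of its isometric circle satisfies
\begin{equation}
\label{eq:radius}
r(\gamma)^2=|z-\gamma^{-1}(\infty)|\,|\gamma(z)-\gamma(\infty)|
\end{equation}
for all $z\in\CC-\{\gamma^{-1}(\infty)\}$.  Let $r(\Gamma)$ be the
largest of these radii.  The maximal cusp lifts to $\{t>r(\Gamma)\}$,
so the meridian has length $\ell/r(\Gamma)$.  We will keep
$r(\Gamma)$ close to $1$ throughout.

\subsection{Joining the cusps}

Choose disjoint disks $\Delta_1,\dots,\Delta_n$ about $p_1,\dots,p_n$
in $S^2-\{p_0\}$.  Form an orientable manifold $W$ from
$S^2\times[-1,1]$ by gluing $\Delta_i\times\{1\}$ to
$\Delta_{i+1}\times\{-1\}$, matching centers, where
$\Delta_{n+1}=\Delta_1$.  The arcs $\{p_i\}\times[-1,1]$ with
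$i\geq1$ join up to a single closed curve $K$.  Put
$A=\{p_0\}\times[-1,1]$, and let $e_i\subset\partial W$ be the curve
$\partial\Delta_i\times\{1\}$.

\begin{lemma}
\label{lemma:group}
There is a torsion free, geometrically finite Kleinian group $\Gamma$,
with domain of discontinuity $\Omega$, such that
$(\HH^3\cup\Omega)/\Gamma\cong W-(K\cup A)$.  Here $A$ is a rank one
cusp, $K$ is a rank two cusp at $\infty$ with meridian
$z\mapsto z+\ell$, and $r(\Gamma)=1$.
\end{lemma}

\begin{proof}
Let the Fuchsian group of $F$ act on $\HH^3$, preserving the plane
$y=0$.  The quotient, with its conformal boundary, is
$F\times[-1,1]$.  The horocusps of length $\ell$ at $p_1,\dots,p_n$
lift to disjoint horodisks in that plane, which extend to disjoint
horoballs in $\HH^3$.

For each $i\geq1$, conjugate in $\mathrm{PSL}(2,\RR)$ so that $p_i$ is
at $\infty$, with stabilizer generated by $z\mapsto z+\ell$.  Its
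horoball is $\{t>1\}$, and the other horoballs lie in $|y|\leq1/2$.
Consider the half spaces $y>2$ and $y<-2$ at each $p_i$, and all their
translates.  In the coordinates at $p_i$, those belonging to other
parabolic points lie over disks of diameter at most $1/2$ tangent to
$\RR$.  So the half spaces are disjoint, and each meets only its own
horoball.

Remove these half spaces.  The quotient is still homeomorphic to
$F\times[-1,1]$, and the punctured disks
$(\Delta_i-p_i)\times\{\pm1\}$ are now the geodesic faces $y=\pm2$.
Glue the face $y=2$ at $p_i$ to the face $y=-2$ at $p_{i+1}$ by
$(z,t)\mapsto(z-4\ii,t)$.  The gluings preserve $t$, so the regions
$\{|y|\leq2,\ t>1\}$ close up to an embedded rank two horocusp with
meridian of length $\ell$.  The resulting manifold is therefore
complete.  With its conformal boundary it is compact outside standard
neighborhoods of two cusps, so it is geometrically finite.  By the
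choice of $\ell$, the horocusp touches itself at a point of $F$.  Thus
$r(\Gamma)=1$.
\end{proof}

The conformal boundary $\Sigma=\Omega/\Gamma$ is $\partial W$,
punctured at the two ends of $A$.

\subsection{A circle packing}

By a \emph{configuration} we mean a $\Gamma$--invariant family of
disjoint open round disks in $\Omega$, finite modulo $\Gamma$, of the
following kind.  Each puncture of $\Sigma$ has a neighborhood which is
the quotient of one of the disks, called a \emph{horodisk}, by a
parabolic subgroup.  The other disks have closure in $\Omega$.  The
components of the complement in $\Omega$ of the closed disks are the
\emph{interstices}.

\begin{theorem}[Brooks]
\label{thm:brooks}
Let $\Gamma$ be torsion free and geometrically finite, with a
configuration whose interstices are simply connected polygons with
finitely many sides.  For every $\epsilon>0$ there is a
$(1+\epsilon)$--quasiconformal homeomorphism $f$ of the sphere,
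conjugating $\Gamma$ to a Kleinian group and taking each disk to a
round disk, such that finitely many orbits of disks can be added to
the image configuration to make every interstice a triangle.
\end{theorem}

This is what is established in the proof of \cite[Theorem 2]{brooks},
building on \cite{brooks:schottky}.  See also
\cite[Chapter 13]{kapovich}, and \cite[Lemma 2.3]{hp}, where it is
applied with horodisks as here.  The proof deforms the group generated
by $\Gamma$ and the reflections in the circles, and it makes no
difference whether two tangent disks lie in the same orbit.

We will also use interstices which project to once-punctured monogons
in $\Sigma$.  When the parabolic is normalized to $z\mapsto z+1$, such
an interstice is the region on one side of a horizontal row of tangent
disks of diameter $1$.  For a triangle or a monogon, the points of
tangency lie on a circle or line orthogonal to the sides.  The disk it
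bounds containing the interstice is the \emph{dual disk}.

\begin{lemma}
\label{lemma:circles}
Let $0<\eta<1/2$.  There is a quasiconformal deformation $\Gamma'$ of
$\Gamma$, with the same meridian at $\infty$ and with
$|r(\Gamma')-1|\leq\eta$, and an invariant family of disjoint round
disks in its domain of discontinuity, finite modulo $\Gamma'$, such
that:
\begin{enumerate}
\item on $\Sigma$, each of the two punctures lies in a once-punctured
monogon, and all other interstices are triangles;
\item each curve $e_i$ runs along a closed chain of disks, passing
from one to the next at their point of tangency;
\item every disk and every dual disk has Euclidean radius less than
$1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $D\subset\Omega$ is a round disk whose distinct translates are
disjoint.  Modulo the stabilizer $\Gamma_\infty$ of $\infty$, these
translates embed disjointly in the torus $\CC/\Gamma_\infty$, so only
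finitely many have diameter greater than $1$.  After shrinking $D$
towards a point, or towards its parabolic point if it is a horodisk,
all translates have diameter at most $1$.  Call a subset of $\Sigma$
\emph{small} if it lies in the image of such a shrunken disk.  Then
every point and each puncture of $\Sigma$ has a small neighborhood.

We choose a configuration in three steps.  First, in the coordinates
at $p_i$, the curve $e_i$ is the line $y=2$.  Place along it a closed
chain of small tangent disks of equal size, centered on the line.
Second, take coordinates at $p_0$ in which $F$ lies over $\RR$ and the
parabolic is $z\mapsto z+1$.  Choose $T$ so large that the half planes
$\pm y>T-1$ project to small neighborhoods of the punctures, disjoint
from the chains.  Place rows of tangent disks of diameter $1$ with
centers on $y=\pm T$, and take the horodisks $\pm y>T+1/2$.  The
interstices between each row and its horodisk are triangles.  Third,
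the rest of $\Sigma$ is compact.  Cut it into cells by a fine graph,
and replace the part of the graph outside the disks already chosen by
chains of much smaller tangent disks, as in \cite{brooks,hp,fps}.  If
the graph is fine enough, every disk is small and every interstice is
a small, simply connected polygon.

Apply Theorem \ref{thm:brooks}, normalizing $f$ to fix $0$, $\ell$ and
$\infty$, and put $\Gamma'=f\Gamma f^{-1}$.  We use $f$ to identify
the two quotient manifolds.  As $\epsilon\to0$, the map $f$ tends to
the identity uniformly on compact sets.  It also conjugates the
lattice $\Gamma_\infty$ to a group of translations.  So for small
$\epsilon$,
\begin{equation}
\label{eq:distortion}
\bigl|\,|f(z)-f(w)|-|z-w|\,\bigr|\leq\eta
\quad\text{whenever } |z-w|\leq1.
\end{equation}
Taking $z$ on the isometric circle of $\gamma$ in \eqref{eq:radius}
gives $|r(f\gamma f^{-1})-r(\gamma)|\leq\eta$.  Hence
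$|r(\Gamma')-1|\leq\eta$.

Add disks to the interstices that are not yet triangles, as in Theorem
\ref{thm:brooks}, and then discard the horodisks.  This gives (1) and
(2).  By \eqref{eq:distortion}, every disk, every triangle, and the
dual disk of every monogon has diameter less than $3/2$.  The three
vertices of a bounded interstice between three tangent disks span an
acute triangle, so the dual disk has radius less than
$(3/2)/\sqrt3<1$.  This proves (3).
\end{proof}

\subsection{Doubling}

Let $DW$ be the double of $W$, and denote mirror images by a bar.
Define a graph $G\subset DW$ as follows.  It has a vertex in each
interstice on $\partial W$, placed at the end of $A$ in the case of a
monogon.  It has an edge through each point of tangency, and two
further edges, $A$ and $\bar A$.  By Lemma \ref{lemma:circles}(1), $G$
is trivalent.  Let $W^*$ be $DW$ with a small open ball about each
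vertex removed.

\begin{lemma}
\label{lemma:double}
The manifold $X=W^*-(G\cup K\cup\bar K)$ has a complete hyperbolic
metric of finite volume, with boundary consisting of totally geodesic
3--punctured spheres.  Its holonomy group contains $\Gamma'$, and
$\{t>1+\eta\}$ projects to an embedded horocusp about $K$ in $X$.
\end{lemma}

\begin{proof}
Call the disks of Lemma \ref{lemma:circles} white and the dual disks
shaded.  A shaded disk consists of its interstice together with the
parts of the adjacent white disks cut off by orthogonal arcs between
consecutive points of tangency.  So the shaded disks are disjoint, and
white and shaded circles cross only at right angles.  Remove from
$\HH^3$ the open half spaces over all these disks, and divide by
$\Gamma'$.  The disks cover all of $\Sigma$ except the finitely many
points of tangency, so the result has finite volume.  Its shaded faces
are ideal triangles and two once-punctured ideal monogons.  Double it
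along the white faces.  The shaded faces double to totally geodesic
3--punctured spheres.  The claim about the horocusp holds because
$r(\Gamma')\leq1+\eta$ and, by Lemma \ref{lemma:circles}(3), the
removed half spaces lie below height $1$.

It remains to identify the double.  Removing the white half spaces
only pushes the white disks inwards, and after doubling, the shaded
half spaces only account for collars of the boundary.  So the double
is homeomorphic to two copies of $W-(K\cup A)$, glued along the white
disks, with the points of tangency deleted.  Compared with $DW$, this
leaves a ball unfilled at each interstice, and these balls touch at
the points of tangency.  Shrinking the balls, and stretching each
point of tangency to an arc, gives $X$.
\end{proof}

Let $S=S^2\times\{0\}\subset W$, and let $E_i$ be the double of the
disk $\Delta_i\times\{1\}$.  The disjoint spheres
$S,\bar S,E_1,\dots,E_n$ cut $DW$ into two pieces $W^+$ and $W^-$,
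each a 3--sphere with balls removed.  We record how they meet the
graph and the two curves.
\begin{itemize}
\item $S$ meets $G$ once, on $A$, and misses $\bar K$.
\item $\bar S$ meets $G$ once, on $\bar A$.
\item $E_i$ meets $\bar K$ once.  It meets $G$ once on each edge
through a point of tangency on $e_i$, and nowhere else.
\end{itemize}
Let $G^\pm$ be the subgraph of vertices and edges lying entirely in
$W^\pm$.  It is connected.  Indeed, the curves $e_i$ cut $\partial W$
into two connected surfaces, and a path between interstices in either
one can be rerouted along the boundary of each disk or half disk that
it enters.

\subsection{Closing up}

A surgery is \emph{integral} if each slope meets the meridian once.
We use the following standard cancellation.

\begin{lemma}
\label{lemma:cancel}
Let $S_1,\dots,S_g$ be disjoint spheres which cut a closed orientable
3--manifold $\widehat Y$ into a copy of $Y$ with balls removed.  Let
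$C_1\cup\dots\cup C_g$ be a link such that $C_i$ meets $S_i$
transversely in one point, and misses $S_j$ for $j>i$.  Then every
integral surgery on this link yields $Y$.
\end{lemma}

\begin{proof}
A regular neighborhood $V$ of $S_1\cup C_1$ is $S^2\times S^1$ with a
ball removed, and it misses the other spheres.  Integral surgery on
$C_1$ turns $V$ into a ball.  In the cut open manifold, $V$ is a
neighborhood of two boundary spheres and an arc joining them, so
replacing it by a ball has the same effect as capping off those two
spheres.  Thus $S_2,\dots,S_g$ and $C_2,\dots,C_g$ satisfy the
hypotheses in the surgered manifold, and we conclude by induction.
\end{proof}

\begin{proposition}
\label{prop:link}
There is a hyperbolic link $K\cup C$ in a closed 3--manifold
$\widehat Y$ such that $X$ embeds isometrically in its complement, and
every integral surgery on $C$ yields $Y$.
\end{proposition}

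\begin{proof}
Let $Z$ be $Y$ with one open ball removed for each vertex of $G$.
Glue $Z$ to $W^*$ to form a closed orientable manifold $\widehat Y$,
and write $S_v$ for the gluing sphere at the vertex $v$.

Choose a rooted spanning tree in each of $G^+$ and $G^-$.  Select the
following edges of $G$: all edges of the two trees, the edge $\bar A$,
and for each $i=1,\dots,n-1$ one edge crossing $E_i$.  Since $Z$ is
connected, there is a system $\tau$ of disjoint arcs in $Z$, ending at
the points of $G\cap\partial Z$, which closes up each selected edge to
a curve of its own, and strings all remaining edges, including $A$,
into a single closed curve $J$.  Let $C$ consist of all these curves
together with $\bar K$.

By a theorem of Myers \cite[Theorem 1.1]{myers}, a proper 1--manifold
in a compact, connected, orientable 3--manifold, meeting each boundary
sphere at least twice, is homotopic rel boundary to one whose exterior
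is irreducible, boundary irreducible, atoroidal and anannular.  Choose
$\tau$ with this property.  By Thurston's hyperbolization theorem
\cite{thurston:bulletin,kapovich}, $Z-\tau$ has a complete hyperbolic
metric of finite volume in which the boundary 3--punctured spheres are
totally geodesic.  Every homeomorphism of 3--punctured spheres is
isotopic to an isometry, so we may glue $Z-\tau$ to $X$ by isometries.
Horospherical annuli with a common small meridian length match up to
form tori, so the resulting metric on $\widehat Y-(K\cup C)$ is
complete.

We now pair spheres with the components of $C$, in the following
order.
\begin{enumerate}
\item The spheres $S_v$, for $v$ not a root, with parents listed
before their children.  Pair $S_v$ with the curve containing the tree
edge from $v$ to its parent.
\item The sphere $\bar S$, paired with the curve containing $\bar A$.
\item The spheres $E_1,\dots,E_{n-1}$, paired with the curves
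containing the selected edges which cross them.
\item The sphere $E_n$, paired with $\bar K$.
\item The sphere $S$, paired with $J$.
\end{enumerate}
Each curve meets its own sphere once.  Apart from this, a curve in (1)
meets only the sphere of the parent, a curve in (2) or (3) meets only
spheres $S_v$, and $\bar K$ misses $S$.  So no curve meets a later
sphere.  Cutting $\widehat Y$ along the listed spheres leaves $Z$ with
$W^+\cap W^*$ and $W^-\cap W^*$ attached, each along the sphere of its
root.  This is $Y$ with balls removed.  Lemma \ref{lemma:cancel} now
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Let $\Lambda$ be the holonomy group of $\widehat Y-(K\cup C)$.  By
Lemma \ref{lemma:double},
\[ 1-\eta\leq r(\Gamma')\leq r(\Lambda)\leq1+\eta. \]
Perform integral surgeries on $C$ with all framings tending to
infinity.  By Proposition \ref{prop:link}, $K$ becomes a sequence of
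knots $K_k$ in $Y$, with the same meridian.  By Thurston's Dehn
surgery theorem (\cite{thurston}, \cite[Chapter E]{bp}), they are
eventually hyperbolic, their holonomy representations converge to that
of $\widehat Y-(K\cup C)$, and their groups $\Lambda_k$ converge
geometrically to $\Lambda$.  Normalize so that the meridian is always
$z\mapsto z+\ell$.

Convergence of the representations gives
$\liminf r(\Lambda_k)\geq r(\Lambda)$.  For the reverse inequality,
choose $\gamma_k\in\Lambda_k$ with $r(\gamma_k)=r(\Lambda_k)$.  This
radius is at most $\ell$ by Shimizu's lemma.  Multiplying $\gamma_k$
on both sides by translations in $\Lambda_k$, we may assume that
$\gamma_k(\infty)$ and $\gamma_k^{-1}(\infty)$ stay bounded.  Then the
$\gamma_k$ lie in a compact set, and all their limit points lie in
$\Lambda$.  So $r(\Lambda_k)\to r(\Lambda)$.  The meridian lengths of
the $K_k$ therefore converge to a number between $\ell/(1+\eta)$ and
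$\ell/(1-\eta)$, and $\eta$ was arbitrary.
\end{proof}

\section{The packing constant lies between $3+2\sqrt2$ and $6$}
\label{sec:constant}

\subsection{A packing with long cusps}

\begin{proposition}
\label{prop:lower}
There is a packing of a punctured sphere in which every horocusp is
longer than $3+2\sqrt2$.
\end{proposition}

\begin{proof}
Subdivide each face of an icosahedron into many congruent equilateral
triangles, and puncture at all vertices.  When all lambda lengths are
$1$, the length at each vertex is its degree.  This is $6$, except at
twelve vertices of degree $5$.  We change finitely many lambda lengths
near each such vertex $v$, and take the subdivision so fine that the
twelve changes affect disjoint sets of vertices.  All lambda lengths
will stay in $[1,2]$, so Lemma \ref{lemma:embedded} applies.

Let $R_0,\dots,R_4$ be the edges of the icosahedron at $v$, in cyclic
order.  They bound five sectors.  In the sector $(R,R')$, let $(i,j)$
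be the vertex reached from $v$ by $i$ steps parallel to $R$ and $j$
steps parallel to $R'$.  Let $Q_{i,j}$ be the rhombus, made of two
triangles, with acute corners $(i,j)$ and $(i+1,j+1)$, and obtuse
corners $(i+1,j)$ and $(i,j+1)$.  If its sides have lambda length $1$
and its diagonal has lambda length $x$, then it contributes $x$ at
each acute corner and $2/x$ at each obtuse corner, in place of $1$ and
$2$.

In the sectors $(R_1,R_2)$ and $(R_4,R_3)$, mark the rhombi $Q_{i,j}$
with $i$ even.  In the sectors $(R_1,R_0)$ and $(R_4,R_0)$, mark those
with $i$ odd.  Mark nothing in $(R_2,R_3)$.  Give the diagonal of each
marked $Q_{i,j}$ lambda length $x_{i+j}$, where
$\sqrt2>x_0\geq x_1\geq\cdots$ is a sequence, eventually equal to $1$,
to be chosen below.  The length at $v$ becomes $3+2x_0$.

Any other vertex on $R_0$, or interior to $(R_2,R_3)$, meets no marked
rhombus and has length $6$.  Each remaining vertex meets exactly two,
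the first at an acute corner and the second at an obtuse corner:
\begin{itemize}
\item an interior vertex $(i,j)$ meets either $Q_{i,j}$ and
$Q_{i,j-1}$, or $Q_{i-1,j-1}$ and $Q_{i-1,j}$;
\item a vertex $(0,j)$ on $R_2$ or $R_3$ meets $Q_{0,j}$ and
$Q_{0,j-1}$;
\item a vertex $(i,0)$ on $R_1$ or $R_4$ meets $Q_{i,0}$ in one sector
and $Q_{i-1,0}$ in the other.
\end{itemize}
So its length is $3+x+2/x'$, where $x$ and $x'$ are adjacent terms of
the sequence.  As $x+2/x$ is decreasing on $[1,\sqrt2]$, this is at
least
\begin{equation}
\label{eq:length}
3+x_0+2/x_0-\max_k\,(x_k-x_{k+1}).
\end{equation}

To gain a little at $v$, we use the sector $(R_2,R_3)$.  Give lambda
length $e^s$ to the edge from $(1,0)$ to $(0,1)$.  Give lambda length
$e^{3s}$ to the edges from $(1,1)$ to $(2,0)$ and $(0,2)$, and
$e^{7s}$ to the edges from $(1,1)$ to $(2,1)$ and $(1,2)$.  The length
at $v$ increases by $e^s-1$.  To first order in $s$, the lengths at
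$(1,0)$ and $(0,1)$ increase by $3s-2s$, and those at $(2,0)$ and
$(0,2)$ increase by $7s-6s$.  The only other vertices affected are
$(1,1)$, $(2,1)$ and $(1,2)$, which had length $6$.  None of these
changes depends on the $x_k$.  Fix $s>0$ so small that these three
lengths stay above $5.9$ and no other length decreases.

Now choose $x_0<\sqrt2$ with $2+e^s+2x_0>3+2\sqrt2$.  Since
$x_0+2/x_0>2\sqrt2$, we may let the sequence decrease to $1$ so slowly
that \eqref{eq:length} also exceeds $3+2\sqrt2$.
\end{proof}

\subsection{An upper bound}

Consider a packing of a punctured sphere in which every horocusp has
length at least $6-\epsilon$, where $\epsilon>0$.  Take the
triangulation of Theorem \ref{thm:delaunay}.  It need not be
simplicial, so we count corners and ends of edges with multiplicity.
We will show that a vertex of degree at most $5$ forces a loss of
density nearby, and that this loss spreads outwards faster than the
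number of vertices can grow.

Suppose a triangle has lambda lengths $a,b,c\geq1$, and opposite
Euclidean angles $\alpha,\beta,\gamma$.  To the corner $\alpha$ assign
\[
h_\alpha=\frac a{bc}=\frac{\cos\beta}b+\frac{\cos\gamma}c,\qquad
g_\alpha=\cos\beta+\cos\gamma,\qquad
k_\alpha=\frac{h_\alpha+g_\alpha}2,
\]
and similarly for the other corners.  The sum of $h$ over the corners
at a vertex is the length of its horocusp.  Grouped by edges, this sum
is $\sum(\cos\theta+\cos\theta')/\lambda$, where each numerator is
nonnegative and each lambda length $\lambda$ is at least $1$.  So it
is at most the sum of $g$.  Hence at every vertex,
\begin{equation}
\label{eq:vertex}
\textstyle\sum k\geq6-\epsilon.
\end{equation}
Define the \emph{deficit} of a triangle to be
$\delta=3-k_\alpha-k_\beta-k_\gamma$.

\begin{lemma}
\label{lemma:triangle}
The deficit is nonnegative, and the sum of $k-1$ over any set of
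corners of a triangle is at most $(1+\sqrt2)\,\delta$.
\end{lemma}

Let $U_0$ be the set of vertices of degree at most $5$, let $U_j$ be
the set of vertices within $j$ edges of $U_0$, and put $u_j=|U_j|$.
Euler's formula gives $\sum_v(\deg v-6)=-12$.  So $u_0>0$, and since
vertices outside $U_j$ have degree at least $6$,
\begin{equation}
\label{eq:degree}
\sum_{v\in U_j}\deg v\leq6u_j-12.
\end{equation}

\begin{lemma}
\label{lemma:growth}
For all $j\geq0$, we have $u_j\leq(1+3j(j+1))\,u_0$.
\end{lemma}

We postpone the proofs of these two lemmas, and first deduce the
bound.

\begin{proposition}
\label{prop:upper}
$P\leq6-1/(86+61\sqrt2)<5.995$.
\end{proposition}

\begin{proof}
Let $D_j$ be the total deficit of the triangles with all three corners
in $U_j$, and let $\sigma_j$ be the sum of $k-1$ over all corners at
vertices of $U_j$.  A triangle with a corner in $U_j$ has all its
corners in $U_{j+1}$.  So by Lemma \ref{lemma:triangle},
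\[ \sigma_j\leq-D_j+(1+\sqrt2)(D_{j+1}-D_j). \]
By \eqref{eq:vertex} and \eqref{eq:degree}, we have
$\sigma_j\geq-\epsilon u_j$.  By \eqref{eq:vertex} and the definition
of $U_0$, we also have $\sigma_0\geq(1-\epsilon)u_0$.  Put
$\rho=1/\sqrt2$, so that $1-\rho=1/(2+\sqrt2)$.  Then
\[
(1-\epsilon)u_0\leq(1+\sqrt2)D_1
\qquad\text{and}\qquad
D_j\leq(1-\rho)\,\epsilon u_j+\rho D_{j+1}.
\]
The $D_j$ are bounded, so iterating the second inequality and using
Lemma \ref{lemma:growth} gives
\[
D_1\leq\epsilon(1-\rho)\sum_{j\geq1}\rho^{j-1}u_j
\leq\epsilon u_0\Bigl(1+\frac6{(1-\rho)^2}\Bigr)
=(37+24\sqrt2)\,\epsilon u_0.
\]
Thus $1-\epsilon\leq(85+61\sqrt2)\,\epsilon$, that is,
$\epsilon\geq1/(86+61\sqrt2)>1/173$.
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:general} with
$Y=S^3$, together with Propositions \ref{prop:lower} and
\ref{prop:upper}.  We finish by proving the two lemmas.

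\begin{proof}[Proof of Lemma \ref{lemma:triangle}]
Assume $a\geq b\geq c$, so that $k_\alpha\geq k_\beta\geq k_\gamma$.
Dividing all sides by $c$ does not decrease any $k$, so we may assume
$c=1$.  Put $x=2\sin(\alpha/2)\in[1,2)$.  Then $a^2=(b-1)^2+bx^2$,
which gives $x\leq a\leq bx$.  As
$(h_\alpha,h_\beta,h_\gamma)=(a/b,\,b/a,\,1/(ab))$, we obtain
\[
h_\alpha\leq x,\qquad h_\alpha+h_\beta\leq x+1/x,\qquad
h_\gamma\leq1/x.
\]
Also $g_\alpha=x\cos\frac{\beta-\gamma}2\leq x$, and
$g_\alpha+g_\beta+g_\gamma=2\cos\alpha+2g_\alpha\leq2-x^2+2x$.
Therefore
\[
2\delta\geq x^2-3x+4-\frac2x=(x-1)\Bigl(x+\frac2x-2\Bigr)
\geq2(\sqrt2-1)(x-1).
\]
So $0\leq x-1\leq(1+\sqrt2)\delta$.  This settles the cases of no
corners and of three corners, and also that of one corner, since
$k_\alpha\leq x$.

For two corners it suffices to show $g_\beta\leq2-1/x$, since then
$k_\alpha+k_\beta\leq x+1$.  If $\alpha\geq\pi/2$, then
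$g_\beta=\cos\alpha+\cos\gamma\leq1$.  Otherwise
$\gamma\geq\pi-2\alpha>0$, so
\[
g_\beta\leq\cos\alpha-\cos2\alpha=1+\tfrac12(2-x^2)(x^2-1)
\leq1+\frac{x-1}x.
\]
The last step holds because $2-x(x+1)(2-x^2)=(x-1)(x^3+2x^2-2)\geq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:growth}]
Fix $j$.  Let $t_j$, $\tau_2$ and $\tau_1$ be the numbers of triangles
with exactly three, two and one corners in $U_j$, and put
$q_j=2u_j-t_j$.  Then \eqref{eq:degree} says
\begin{equation}
\label{eq:one}
2\tau_2+\tau_1\leq3q_j-12.
\end{equation}
A subcomplex of the sphere whose components all meet $U_0$ has Euler
characteristic at most $u_0+1$.  We apply this twice.  The subcomplex
spanned by $U_j$ has $u_j$ vertices, $(3t_j+\tau_2)/2$ edges and $t_j$
triangles.  Hence
\begin{equation}
\label{eq:two}
\tau_2\geq q_j-2u_0-2.
\end{equation}
The union of the triangles with a corner in $U_j$ has $u_{j+1}$
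vertices and $t'=t_j+\tau_2+\tau_1$ triangles.  An edge with just one
side in this union has no end in $U_j$, so there are at most $\tau_1$
such edges, and at most $(3t'+\tau_1)/2$ edges in all.  Hence
\begin{equation}
\label{eq:three}
2u_{j+1}\leq t'+\tau_1+2u_0+2.
\end{equation}

From \eqref{eq:one} and \eqref{eq:two} we get
$\tau_1\leq q_j+4u_0-8$ and $\tau_2+2\tau_1\leq3q_j+6u_0-18$.
Substitute these in \eqref{eq:three}, and use $t'\leq t_{j+1}$, to
obtain
\[
q_{j+1}\leq q_j+6u_0\qquad\text{and}\qquad u_{j+1}-u_j\leq q_j+4u_0.
\]
Since $q_0\leq2u_0$, induction gives $q_j\leq(6j+2)u_0$.  So
$u_{j+1}-u_j\leq6(j+1)u_0$, and the lemma follows by summing.
\end{proof}

\end{document}
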